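\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Ql}{\Q_l}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\Zlbar}{\overline{\Z}_l}
\newcommand{\Flbar}{\overline{\F}_l}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\bar r}
\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\Wbar}{\overline{W}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tv}{\tilde v}
\newcommand{\tw}{\tilde w}
\newcommand{\Wcoh}{W^{\operatorname{coh}}}
\DeclareMathOperator{\GL}{GL}
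\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ord}{\mathrm{ord}}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Serre weights for sums of characters]{Serre weights for sums of characters, and the converse to Mazur's inequality.}
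\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Ql$. We show that a sum of mod $l$ characters of $G_K$ has a semistable lift with given regular Hodge--Tate weights if and only if its tame inertia weights satisfy Mazur's inequality. The prime, the field, the dimension and the weights are arbitrary, and no genericity is assumed. The result comes from a set of Serre weights that we define in every rank by the cohomology of unipotent groups, and all of whose members we show give rise to crystalline lifts. The lifts are found in the Galois representations of cusp forms on $U(n,n)$ which are congruent to mod $l$ Eisenstein classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{}
The weight part of Serre's conjecture leads to a local question. Given a finite extension $K/\Ql$ and a representation $\rhobar:G_K\to\GL_n(\Flbar)$, for which Hodge--Tate weights does $\rhobar$ have a crystalline, or a semistable, lift? In rank two, Barnet-Lamb, Gee and Geraghty \cite{BLGG} proved the modularity of all the predicted weights for arbitrary $K$, and Gee, Liu and Savitt \cite{GLS} showed that there are no others. The lifts required in \cite{BLGG} can be written down, because they are reducible or induced.

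In higher rank such lifts account for only some of the expected weights \cite{Her,GHS}, even in the setting of companion forms, where $\rhobar$ is a sum of characters (compare \cite{GG}). For $K$ unramified, $l$ large and $\rhobar$ generic, much is known from the study of local models \cite{LLHLM,FLH}. Away from that range the general results are mostly obstructions. The oldest is the bound on tame inertia weights by Hodge--Tate weights, which was proposed by Serre \cite{Ser} and whose sharp form is an analogue of Mazur's inequality \cite{CaS}. For crystalline representations over unramified fields there are finer obstructions, due to Bartlett \cite{Bar} and to Bhatt, Gee and Kisin \cite{BGK}. Emerton and Gee \cite{EG} have shown that crystalline lifts always exist, but their theorem does not allow one to prescribe the weights.

Our main theorem says that for sums of characters, Mazur's inequality is the only obstruction to a semistable lift of regular weight. Put $\eta=(n-1,\dots,1,0)$. For $a,h\in\Z^n$ with $h_1\ge\dots\ge h_n$, write $a\preceq h$ if $a$ and $h$ have the same sum and any $r$ entries of $a$ sum to at most $h_1+\dots+h_r$. The rest of the notation is explained in Section \ref{notation}.

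\begin{ithm}\label{A}
Let $l$ be any prime, let $K/\Ql$ be any finite extension, and let $\rhobar=\chi_1\oplus\dots\oplus\chi_n$ be a sum of characters $G_K\to\Flbar^\times$. For any $\lambda\in(\Z^n_+)^{\Hom(K,\Qlbar)}$, the following are equivalent.
\begin{enumerate}
\item $\rhobar$ has a semistable lift whose Hodge--Tate weights at each $\tau$ are $\lambda_\tau+\eta$.
\item There are $a_\tau\in\Z^n$ with $a_\tau\preceq\lambda_\tau+\eta$ such that $\chi_i|_{I_K}=\prod_\tau\omega_\tau^{a_{\tau,i}}$ for all $i$.
\end{enumerate}
If $K/\Ql$ is unramified, and $\tau^+$ is defined by $\omega_{\tau^+}=\omega_\tau^l$, then these conditions imply that $\rhobar$ has a crystalline lift whose weights at each $\tau$ are $l(\lambda_{\tau^+}+\eta)$.
\end{ithm}

Every semisimple $\rhobar$ becomes a sum of characters over an unramified extension. So, if such extensions are allowed, Theorem \ref{A} gives the complete list of tame inertia weights of semistable representations of each regular Hodge type (Corollary \ref{inertial}). Its last sentence is a converse to the main theorem of \cite{BGK}, for the trivial Weyl element and all regular weights divisible by $l$. Such a converse is conjectured there for $l$-restricted weights, and is noted to fail for general weights.

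Theorem \ref{A} follows from a statement about individual Serre weights. In Section \ref{weights} we attach to a sum of characters $\rhobar$ a set $\Wcoh(\rhobar)$ of Serre weights. Let $N_B$ be the group of upper triangular unipotent matrices. Then $\Wcoh(\rhobar)$ contains $\sigma$ whenever $H^*(N_B(\cO_K),\sigma)$ contains a character $(\xi_1,\dots,\xi_n)$ of the diagonal torus such that $\rhobar|_{I_K}\cong\bigoplus_i\omega_{\xi_i}\ebar^{\,i-n}$. For $n=2$ it is the explicit set of weights of \cite{BLGG}.

\begin{ithm}\label{B}
Let $l$, $K$, $\rhobar$ and $\lambda$ be as in Theorem \ref{A}. If the reduction of the algebraic representation of highest weight $\lambda$ has a Jordan--H\"older factor in $\Wcoh(\rhobar)$, then $\rhobar$ has a crystalline lift of Hodge type $\lambda$.
\end{ithm}

In the notation of \cite{GHS}, this says that $\Wcoh(\rhobar)\subset W^\forall_{\mathrm{cris}}(\rhobar)$. The proof is global, and it also gives a modularity theorem with prescribed Serre weight.

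\begin{ithm}\label{C}
Let $F$ be a CM field containing an imaginary quadratic field in which $l$ splits. Let $\tv|l$ be a place of $F$ over the place $v$ of $F^+$, put $K=F_{\tv}$, and assume that $[F^+:\Q]>8n^2[K:\Ql]+1$. Let $\rbar=\psi_1\oplus\dots\oplus\psi_{2n}$ be a sum of characters $G_F\to\Flbar^\times$ with $\psi_i\psi_{2n+1-i}^c=\ebar^{\,1-2n}$. Assume that there is a prime $p\ne l$, totally split in $F$, above which $\rbar$ is unramified and no two Frobenius eigenvalues have ratio $p$. Write $\psi_i|_{I_K}=\omega_{\xi_i}\ebar^{\,i-2n}$.

Let $\sigma$ be a Serre weight of $\GL_{2n}$ over $K$ such that $(\xi_1,\dots,\xi_{2n})$ occurs in $H^*(N_B(\cO_K),\sigma)$. Then $\rbar$ occurs in the middle cohomology of $U(n,n)$ with weight $\sigma$ at $v$. For each algebraic weight $\mu$ whose reduction contains $\sigma$, it is the reduction of the Galois representation of a cusp form which is unramified and of weight $\mu$ at $v$.
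\end{ithm}

We do not prove the whole weight part of Serre's conjecture in rank $n$. Our method does not reach irreducible summands of dimension greater than one over $K$ itself. We do not claim that $\Wcoh(\rhobar)$ contains every Serre weight of $\rhobar$, and Theorem \ref{C} concerns only reducible $\rbar$.

Here is the idea of the proof. The groups $H^*(N_B(\cO_K),\sigma)$ are the cohomology of the nilmanifolds at the cusps of a Shimura variety for $U(n,n)$. We fix the weight and level at $v$, and pass to infinite level at the other places above $l$. After localising at $\rbar$, the cohomology lies in the middle degree and is dual to a torsion-free Iwasawa module, whose higher $\Ext$ groups compute the boundary. Any nonzero boundary class, in any degree, therefore forces this module to have positive rank. The rank is an Euler characteristic, so it is visible in characteristic zero. To see that the boundary strata do not cancel one another, we compare their characteristic varieties and argue by induction on $n$. A version of the argument with an ordinary projector at $v$ then isolates a representation of dimension $n$.

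Several of these ideas have a history. That boundary cohomology produces congruences with cusp forms is a theme of Harder's work \cite{Har} and of \cite{Sch}. Auxiliary $l$-adic places of large degree are used in \cite{ACC,CN} to move classes from the Siegel boundary to the middle degree, for the purpose of proving local-global compatibility. Our use of ordinary parts follows those papers, and rests on computations of Emerton \cite{Eme} and Hauseux \cite{Hau}. The duality argument is in the style of Calegari and Emerton \cite{CE}; see \cite{Pan} for a recent density theorem for the middle cohomology of Hilbert modular varieties. The deepest input is the vanishing theorem of Caraiani and Scholze \cite{CS}, in the form proved by Koshikawa \cite{Kos}.

Section \ref{definitions} sets up the cohomology groups and states the results that we quote. Section \ref{lifting} proves the lifting theorem and the inductive step. Section \ref{weights} is local: it defines $\Wcoh(\rhobar)$, computes with the Steinberg representation, and recalls the proof of Mazur's inequality. The three theorems are deduced in Section \ref{main}. Appendix \ref{appendix} bounds the degrees in which the boundary has cohomology.

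\subsection{Notation and conventions}\label{notation}
The field $K$ has ring of integers $\cO_K$, uniformiser $\varpi$, and residue field $k$ of order $q=l^f$. We write $G_K\supset I_K$ for its absolute Galois group and inertia group. The Artin map sends uniformisers to geometric Frobenius elements. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$ and reduction $\ebar$. We fix an isomorphism $\Qlbar\cong\C$ and suppress it from the notation.

For a smooth character $\xi:\cO_K^\times\to\Flbar^\times$, put $\omega_\xi=\xi^{-1}\circ\Art_K^{-1}$, a character of $I_K$. An embedding $\tau:K\hookrightarrow\Qlbar$ reduces to such a character $\bar\tau$. We put $\omega_\tau=\omega_{\bar\tau}$ and $\Nm=\prod_\tau\bar\tau$, so that $\omega_{\Nm}=\ebar^{\,-1}|_{I_K}$. A crystalline character $\psi$ with weights $a_\tau$ and $\varphi^f$-eigenvalue $\alpha$ satisfies
\begin{equation}\label{character}
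\psi(\Art_K x)=\alpha^{\operatorname{val}_K(x)}\prod_\tau\tau(x)^{-a_\tau}\qquad(x\in K^\times).
\end{equation}

Let $\Z^n_+$ be the set of nonincreasing $n$-tuples of integers. A de Rham representation has \emph{Hodge type} $\lambda\in(\Z^n_+)^{\Hom(K,\Qlbar)}$ if its weights at $\tau$ are $\lambda_\tau+\eta$. A \emph{lift} of $\rhobar$ is a continuous representation $G_K\to\GL_n(\Zlbar)$ with reduction isomorphic to $\rhobar$.

Our coefficient ring $\cO$ is the ring of integers of a finite extension $E/\Ql$, with residue field $\F$. We enlarge it without comment, so that the finitely many simple modules in any argument are absolutely simple. We write $W_\lambda$ for the tensor product over $\tau$ of the dual Weyl modules over $\cO$ of highest weight $\lambda_\tau$, on which $\GL_n(\cO_K)$ acts through $\tau$. We put $\Wbar_\lambda=W_\lambda\otimes\F$. A \emph{Serre weight} is an irreducible mod $l$ representation of $\GL_n(k)$, and $\St_n$ is the Steinberg representation. Cohomology of profinite groups is continuous cohomology, and $V^\vee$ is the linear dual of $V$.

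\section{Definitions}\label{definitions}

\subsection{}
Let $F$ be a CM field containing an imaginary quadratic field $F_0$ in which $l$ splits. Let $v|l$ be a place of $F^+$ with $F_v^+=K$, and let $\Sigma$ be the set of the other places of $F^+$ above $l$. Put $g=[F^+:\Q]$. We consider integers $n\ge0$ such that
\begin{equation}\label{degree}
g>8n^2[K:\Ql]+1.
\end{equation}
This condition passes from $n$ to $n-1$, and for $n\geq1$ it forces $\Sigma\neq\emptyset$.

Let $G=G_n$ be the unitary group over $\cO_{F^+}$ of the form $\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$, where $\Psi$ is the $n\times n$ antidiagonal matrix of ones. For each place $w$ of $F^+$ that splits in $F$, we choose $\tw|w$ and identify $G(F_w^+)$ with $\GL_{2n}(F_{\tw})$. Standard parabolic subgroups are block upper triangular. Their Levi factors have the form
\begin{equation}\label{levi}
M=\prod_{i=1}^s\Res_{F/F^+}\GL_{m_i}\times G_{n-m},\qquad m=m_1+\dots+m_s .
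\end{equation}
For a neat compact open subgroup $U\subset G(\A_{F^+}^\infty)$, let $X_U$ be the locally symmetric space of level $U$. It is a complex manifold of dimension $d=n^2g$. Let $\partial X_U$ be its Borel--Serre boundary.

At $v$ we treat two cases together. Each consists of an element $z\in\GL_{2n}(K)$ and a parabolic subgroup $Q=LR$ of $\GL_{2n}$, with Levi factor $L$ and unipotent radical $R$.
\begin{itemize}
\item In the \emph{spherical case}, $z=1$ and $Q=L=\GL_{2n}$.
\item In the \emph{ordinary case}, $z=\diag(\varpi1_n,1_n)$, and $Q$ is block upper triangular with $L=\GL_n\times\GL_n$.
\end{itemize}
Let $J\subset\GL_{2n}(\cO_K)$ be the preimage of $Q(k)$, and let $\Delta$ be the monoid $\bigcup_{i\ge0}Jz^iJ$. When $n=0$ the groups are trivial and $X_U$ is a point; in the ordinary case we then take $\Delta$ to be the free monoid on $z$.

A \emph{coefficient module} $\cW$ is a finite-dimensional $\F[\Delta]$-module which is smooth for $J$. We write $\cW^{\ord}$ for the summand on which $z$ is invertible. It is stable under $L(\cO_K)$. The projection $J\to L(k)$ extends to a homomorphism $\Delta\to L(k)$ which kills $z$, so a representation $\sigma$ of $L(k)$ is a coefficient module. In the ordinary case, for $a\in\F^\times$, we write $\sigma_a$ for its twist on which $z$ acts by $a$.

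\begin{lem}\label{transfer}
In the ordinary case, let $\sigma$ be an irreducible representation of $L(k)$. If $\sigma_a$ is a Jordan--H\"older factor of $\cW^{\ord}$ for the action of $L(\cO_K)$ and $z$, then it is a Jordan--H\"older factor of $\cW$ for the action of $\Delta$.
\end{lem}

\begin{proof}
We may assume that $\cW$ is simple. Let $A$ be the image of $\F[\Delta]$ in $\End(\cW\oplus\sigma_a)$. A large and sufficiently divisible power of $z$ is an idempotent $e\in A$, and $e\cW=\cW^{\ord}$. Every element of $\Delta$ has the form $uxz^i\bar u$, with $u\in R(\cO_K)$, $x\in L(\cO_K)$, and $\bar u\in J$ in the opposite unipotent radical. Smoothness gives $eu=e=\bar ue$. Hence $eAe$ is generated by $L(\cO_K)$ and $z$. So the simple $eAe$-modules $e\cW$ and $e\sigma_a$ are isomorphic. A simple $A$-module $V$ with $eV\ne0$ is determined by $eV$, and therefore $\cW\cong\sigma_a$.
\end{proof}

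Fix an integer $D\ge3$ prime to $l$. Let $U^l$ be the principal congruence subgroup of level $D$ away from $l$, and put
\[
H=\prod_{w\in\Sigma}\bigl(1+l^2M_{2n}(\cO_{F_{\tw}})\bigr).
\]
A finite-dimensional smooth representation $\cW$ of $J$ defines local systems, whose sections satisfy $s(xu)=u_v^{-1}s(x)$. We put
\[
\tH^i(\cW)=\varinjlim_{H'\subset H}H^i(X_{U^lJH'},\cW),
\]
the limit being over open subgroups. In the same way we define $\tH^i_c(\cW)$ using compact supports, and $\tH^i_\partial(\cW)$ using the boundary. These are admissible smooth representations of $H$.

Let $\T$ be the tensor product of the spherical Hecke algebras over $\cO$ at the places of $F^+$ whose residue characteristic splits in $F_0$ and does not divide $lD$. It acts on all these groups, and so does $U_v=[JzJ]$ if $\cW$ is a coefficient module. The action is locally finite. A maximal ideal $\m\subset\T$ with finite residue field is \emph{generic} if there is a prime $p\nmid lD$, totally split in $F$, such that the Satake parameters of $\m$ at every $w|p$ satisfy $\alpha_i/\alpha_j\ne p$ for $i\ne j$.

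\begin{thm}[Caraiani--Scholze, Koshikawa]\label{vanishing}
If $\m$ is generic, then $\tH^i(\cW)_\m=0$ for $i<d$, and $\tH^i_c(\cW)_\m=0$ for $i>d$.
\end{thm}

\begin{proof}
At finite level, with constant coefficients and for the similitude group, this is \cite[Theorem 1.3]{Kos}. That theorem uses only the Hecke algebra at $p$, and makes no irreducibility assumption. At principal level, our space is open and closed in the one for the similitude group \cite[\S2.1]{CS}. The Hochschild--Serre spectral sequence gives the first assertion for every level and every $\cW$. The second follows by Poincar\'e duality, since the transpose of a generic ideal is generic.
\end{proof}

\begin{thm}[{\cite[Theorem 2.3.3]{ACC}}]\label{galois}
Let $\pi$ be a cuspidal automorphic representation of $G(\A_{F^+})$ which has cohomology with coefficients in an algebraic representation, of highest weight $\mu$ at $v$. There is a continuous semisimple representation $r(\pi):G_F\to\GL_{2n}(\Qlbar)$ which is de Rham of Hodge type $\mu$ at $\tv$, and which satisfies
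\[
\WD(r(\pi)|_{G_{F_w}})^{F\text{-}ss}\cong\rec\bigl(\pi_w\otimes|\det|^{(1-2n)/2}\bigr)
\]
at every place $w$ of $F$ whose residue characteristic splits in $F_0$. This includes $w=\tv$.
\end{thm}

We next introduce Eisenstein ideals. Let $\theta=(\theta_1,\dots,\theta_n)$ be a tuple of smooth characters $F^\times\backslash(\A_F^\infty)^\times\to\F^\times$, whose conductors away from $l$ divide $D$. Using the first $n$ diagonal entries, we view $\theta$ as a character of the diagonal torus of $G$. Put $\theta_{2n+1-i}=(\theta_i\circ c)^{-1}$. At a split place $w$, the character $\theta$ is then $\theta_{1,\tw}\otimes\dots\otimes\theta_{2n,\tw}$. Composing the unnormalised Satake transform with $\theta$ defines a maximal ideal $\m_\theta\subset\T$. In the normalisation of Theorem \ref{galois} it corresponds to
\begin{equation}\label{eisenstein}
\rbar_\theta=\bigoplus_{i=1}^{2n}(\theta_i\circ\Art_F^{-1})\,\ebar^{\,i-2n}.
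\end{equation}
We call $\theta$ \emph{generic} if $\m_\theta$ is. In that case $\theta'=(\theta_2,\dots,\theta_n)$ is generic for $G_{n-1}$, since $\rbar_{\theta'}\ebar^{\,-1}$ is a summand of $\rbar_\theta$.

For a $\T[U_v]$-module $V$ of the above kind, let $V_\theta$ be the summand of $V_{\m_\theta}$ on which the residual eigenvalues of $U_v$ lie in $\theta(z)\F_l^\times$. In the spherical case $V_\theta=V_{\m_\theta}$. In the ordinary case $\theta(z)=\prod_{i\le n}\theta_{i,\tv}(\varpi)$.

\subsection{}
We recall some properties of $\Lambda=\F[[H]]$ (see \cite[Chapter 7]{DDMS}). As $H$ is uniform, $\Lambda$ is a local noetherian domain of finite global dimension. Its graded ring is the symmetric algebra on
\[
\h=(H/H^l)\otimes_{\F_l}\F=\prod_{w\in\Sigma}M_{2n}(\cO_{F_{\tw}}/l)\otimes_{\F_l}\F.
\]
Let $V$ be an admissible representation of $H$. We write $\rank V$ for the $\Lambda$-rank of $V^\vee$. We write $\Supp V\subset\h^\vee$ for the support of the graded module of $V^\vee$, taken with respect to any good filtration. If $A$ is a standard parabolic subgroup, its unipotent radical, or a factor of its Levi subgroup, let $\h_A\subset\h$ be the span of $H\cap A$. We use the following standard facts.
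\begin{itemize}
\item We have $\rank V=\sum_i(-1)^i\dim H^i(H,V)$. This is positive if and only if $\Supp V=\h^\vee$.
\item In a short exact sequence, the support of the middle term is the union of the other two supports. The support of an external tensor product is the product of the supports.
\item If $P=MN$ is standard and $V$ is an admissible representation of $H\cap M$, then
\begin{equation}\label{support}
\Supp\Ind_{H\cap P}^HV=\{x\in\h^\vee: x|_{\h_N}=0,\ x|_{\h_M}\in\Supp V\}.
\end{equation}
\end{itemize}
For the last fact, the dual of the induced representation is $\Lambda\otimes_{\F[[H\cap P]]}V^\vee$. An ordered basis of $H\cap P$ extends to one of $H$, so passing to graded modules commutes with this tensor product.

\begin{defn}
For generic $\theta$ and a coefficient module $\cW$, put $m_\theta(\cW)=\rank\tH^d(\cW)_\theta$.
\end{defn}

Note that $m_\theta(\sigma_a)=m_\theta(\sigma)$ for $a\in\F_l^\times$, and that $m_\theta(\F)=1$ when $n=0$.

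\section{A lifting theorem}\label{lifting}

\subsection{}
We first show that the number $m_\theta(\cW)$ detects all of the cohomology.

\begin{prop}\label{middle}
Let $\m$ and $\theta$ be generic.
\begin{enumerate}
\item We have $\tH^i(\cW)_\m=0$ for $i\ne d$, and $\tH^d_c(\cW)_\m\cong\tH^d(\cW)_\m$. For $i<d$ we have $\tH_c^i(\cW)_\m\cong\tH_\partial^{i-1}(\cW)_\m$.
\item The function $m_\theta$ is additive in short exact sequences of coefficient modules.
\item If $\tH^*_\partial(\cW)_\theta\ne0$, then $m_\theta(\cW)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{bound}, $\tH^i_\partial(\cW)=0$ for $i\ge d-1$. Hence $\tH^i_c(\cW)\to\tH^i(\cW)$ is an isomorphism for $i\geq d$. Now (1) follows from Theorem \ref{vanishing} and the long exact sequence of the boundary. It holds for every finite-dimensional smooth representation of $J$. In particular $\cW\mapsto\tH^d(\cW)_\theta$ is exact, which gives (2).

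For (3) we use the Poincar\'e duality spectral sequence \cite[\S1.3]{CE}
\[
\Ext^a_\Lambda\bigl(\tH^b(\cW^\vee)^\vee,\Lambda\bigr)\Longrightarrow\tH_c^{2d-a-b}(\cW)^\vee .
\]
The module $\tH^b(\cW^\vee)^\vee$ is the inverse limit under trace maps of the groups $H_c^{2d-b}(X_{U^lJH'},\cW)$. This gives it an action of $\T[U_v]$, for which the spectral sequence is equivariant. Let $\m'$ be the transpose of $\m_\theta$, and put $A=\tH^d(\cW^\vee)_{\m'}^\vee$. By (1) the spectral sequence degenerates after localisation, and gives
\begin{equation}\label{ext}
\Ext^a_\Lambda(A,\Lambda)\cong\tH_c^{d-a}(\cW)_{\m_\theta}^\vee\qquad(a\geq0).
\end{equation}
Exchange $(\cW,\m_\theta)$ with $(\cW^\vee,\m')$ and take $a=0$. This exhibits $A$ as the $\Lambda$-dual of a module, so $A$ is torsion-free.

By \eqref{ext} with $a=0$, the summand $A_\theta$ has rank $m_\theta(\cW)$. If this is zero then $A_\theta=0$. Then $\tH^*_c(\cW)_\theta=0$ by \eqref{ext}, and $\tH^*_\partial(\cW)_\theta=0$ by (1).
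\end{proof}

Let $n\geq1$ and $\mu\in(\Z^{2n}_+)^{\Hom(K,\Qlbar)}$. Put $\alpha_\mu=1$ in the spherical case, and
\[
\alpha_\mu=\prod_\tau\tau(\varpi)^{\mu_{\tau,n+1}+\dots+\mu_{\tau,2n}}
\]
in the ordinary case. We let $Jz^iJ$ act on $W_\mu$ by $\alpha_\mu^{-i}$ times the algebraic action. This defines an action of $\Delta$ which preserves the lattice.

\begin{thm}\label{lift}
Let $\theta$ be generic, and let $\cS$ be a representation of $L(k)$ on a finite free $\cO$-module. Suppose that the coefficient module $\Wbar_\mu\otimes\cS$ has a Jordan--H\"older factor $\sigma$ with $m_\theta(\sigma)>0$. Then there is a cuspidal cohomological representation $\pi$ of $G(\A_{F^+})$, of weight $\mu$ at $v$, such that
\begin{itemize}
\item the semisimplified reduction of $r(\pi)$ is $\rbar_\theta$, and
\item the operator $\alpha_\mu^{-1}[JzJ]$ on $(\pi_v\otimes\cS)^J$ has an integral eigenvalue whose reduction lies in $\theta(z)\F_l^\times$.
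\end{itemize}
\end{thm}

\begin{proof}
We extend $\mu$ to the embeddings that induce places of $\Sigma$. For an embedding $\tau$, let $S_\tau$ be the set of integers
\[
\sum_{i\in I}(\mu_{\tau,i}-i)-\sum_{i\in I'}(\mu_{\tau,i}-i),
\]
where $I,I'\subset\{1,\dots,2n\}$ are disjoint, nonempty and of the same size. Fix $\tau_1$ above $v$ and $\tau_0$ above $\Sigma$. Take $\mu_{\tau_0}=C(2^{2n},\dots,4,2)$ with $C$ so large that $S_{\tau_0}\cap S_{\tau_1}=\emptyset$, and take the remaining new weights to be zero. Let $W_\Sigma$ be the corresponding lattice. Put $\cV=W_\mu\otimes\cS\otimes W_\Sigma$ and $U=U^lJH$.

The group $H$ acts trivially on $W_\Sigma\otimes\F$. By Hochschild--Serre and Proposition \ref{middle}, the Euler characteristic of $H^*(X_U,\cV\otimes\F)_\theta$ is
\[
(-1)^d\,\dim(W_\Sigma\otimes\F)\;m_\theta(\Wbar_\mu\otimes\cS)\ne0 .
\]
It equals the Euler characteristic of $H^*(X_U,\cV)_\theta\otimes E$, which is therefore nonzero.

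By Franke's theorem \cite{Fra}, $H^*(X_U,\cV)\otimes\C$ is the relative Lie algebra cohomology of the space of automorphic forms with the generalised infinitesimal character of $\cV^\vee$. We claim that all these forms are cuspidal. Suppose that one has a nonzero constant term along a proper standard parabolic, with Levi factor \eqref{levi}. This constant term is finite under the central split torus $x\mapsto\diag(x1_m,1_{2n-2m},x^{-1}1_m)$ of $M$. It thus gives rise to an id\`ele class character of $F^+$. By the Harish-Chandra isomorphism, the exponent of this character at the real place corresponding to $\tau$ lies in $S_\tau$, up to a real shift independent of $\tau$. By the unit theorem these real exponents are all equal. This contradicts the choice of $\mu_{\tau_0}$.

So some cuspidal $\pi$ contributes to $H^*(X_U,\cV)_\theta\otimes\C$. The second assertion holds by the definition of the $\theta$-part. The first follows from Theorem \ref{galois} and the Chebotarev density theorem.
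\end{proof}

\subsection{}
We now produce boundary classes. The boundary has one stratum $X^P$ for each proper standard parabolic $P=MN$. At level $U=U^lJH$ this stratum is a finite disjoint union, indexed by the double cosets $P(\A^\infty_{F^+})\gamma U$. We choose each $\gamma$ with $\gamma_\Sigma\in\prod_{w\in\Sigma}\GL_{2n}(\cO_{F_{\tw}})$, and we write $Y_\gamma$ for the tower above the corresponding piece. Let $X^M$ be the tower of locally symmetric spaces for $M$ of levels $U^lJH'\cap M$. We use the notation $\tH_c^*$ for these towers too.

The monoid $\Delta_M$ generated by $J\cap M$ and $z$ conjugates $N(\cO_K)$ into itself. It therefore acts on $H^j(N(\cO_K),\cW)$, by conjugation followed by corestriction.

\begin{lem}\label{strata}
Let $\cW$ be a coefficient module.
\begin{enumerate}
\item The support of $\tH_c^*(Y_\gamma,\cW)$ lies in $(\Ad(\gamma_\Sigma^{-1})\h_N)^\perp$. In particular $\tH^*_\partial(\cW)$ has rank zero.
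\item The $\T[U_v]$-module $\tH_c^*(Y_1,\cW)$ is a quotient of $\tH^*_c(X^P,\cW)$. There is a $\T[U_v]$-equivariant spectral sequence
\begin{equation}\label{leray}
E_2^{i,j}=\Ind_{H\cap P}^H\tH^i_c\bigl(X^M,H^j(N(\cO_K),\cW)\bigr)\Longrightarrow\tH_c^{i+j}(Y_1,\cW).
\end{equation}
On the left, $\T$ acts by the unnormalised Satake transform and $U_v$ acts by $[(J\cap M)z(J\cap M)]$.
\end{enumerate}
\end{lem}

\begin{proof}
This is the usual description of the strata; compare \cite[\S3]{NT} and \cite[\S4.1]{CN}. The cohomology of $Y_1$ is induced from $H\cap P$, from that of the tower of spaces for $P$ of levels $U^lJH'\cap P$. Each of these spaces is a bundle over $X^M$ with compact nilmanifolds as fibres. The fundamental group of a fibre is nilpotent, with pro-$l$ completion $N(\cO_K)\times(H'\cap N)$, and it has the same cohomology with coefficients in $\cW$ as this completion. In the limit over $H'$, the second factor contributes only in degree zero. So the Leray spectral sequences give \eqref{leray}. Applying the same argument at level $\gamma U\gamma^{-1}$ and using \eqref{support}, we obtain (1).

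By the Iwasawa decomposition, the operators in $\T$ preserve $Y_1$ and act as stated. For $U_v$, note that $JzJ$ is the disjoint union of the cosets $uzJ$, where $u$ runs over $R(\cO_K)/zR(\cO_K)z^{-1}$. The elements $uz$ lie in $P(K)$, and they also represent the cosets in $(J\cap P)z(J\cap P)$. Thus restriction to $Y_1$, which is surjective, intertwines $U_v$ with $[(J\cap P)z(J\cap P)]$.

Write $J_M=J\cap M$. This last operator is the composite of restriction to $(J_M\cap z^{-1}J_Mz)\ltimes N(\cO_K)$, conjugation by $z$, and corestriction from $(J_M\cap zJ_Mz^{-1})\ltimes zN(\cO_K)z^{-1}$. Each of the three maps is compatible with the Leray spectral sequence, and together they induce the stated operator on $E_2$.
\end{proof}

Now let $n\ge1$. From here on $P=MN$ denotes the standard parabolic with $M=T_1\times G_{n-1}$, where $T_1=\Res_{F/F^+}\GL_1$. At $v$, the group $N$ occupies the first row and the last column. The group $T_1(\cO_K)=\cO_K^\times\times\cO_K^\times$ occupies the first and last diagonal entries. We mark with a prime the objects attached to $G_{n-1}$. Thus $d'=(n-1)^2g$, $M\cap L=T_1\times L'$ and $\Delta_M\cong T_1(\cO_K)\times\Delta'$.

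Let $\delta$ be the character of $(M\cap L)(\cO_K)$ on the top cohomology of the abelian group $(N\cap R)(\cO_K)$. It is trivial in the spherical case. In the ordinary case it is the inverse of the norm of the determinant of the adjoint action on $N\cap R$, so
\begin{equation}\label{delta}
\delta(\diag(x,A_1,A_2,y))=\Nm\bigl(x^{-n}\det(A_1)^{-1}\det(A_2)\,y^n\bigr)
\end{equation}
for $x,y\in\cO_K^\times$ and $A_1,A_2\in\GL_{n-1}(\cO_K)$.

\begin{thm}\label{step}
Let $\theta$ be generic, and put $\xi=\theta^{-1}|_{T_1(\cO_K)}$. Let $\sigma$ be a representation of $L(k)$. Suppose that
\[
H^*((N\cap L)(\cO_K),\sigma)\otimes\delta
\]
has a Jordan--H\"older factor $\xi\boxtimes\sigma'$ with $m_{\theta'}(\sigma')>0$. Then $m_\theta(\sigma)>0$.
\end{thm}

\begin{proof}
By Proposition \ref{middle}(3), it is enough to show that $\tH^*_\partial(\sigma)_\theta\ne0$. Call an admissible representation of $H$ \emph{negligible} if its support does not contain the linear space $(\h_N+\h_{T_1})^\perp$. Since this space is irreducible, the negligible representations form a Serre subcategory.

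Call an admissible representation of $H\cap M$ negligible if its induction is. Suppose that $V_1$ and $V_2$ are admissible representations of $H\cap T_1$ and $H\cap G_{n-1}$. By \eqref{support}, $V_1\boxtimes V_2$ fails to be negligible exactly when $V_1\ne0$ and $\rank V_2>0$.

\emph{Step 1: the other strata are negligible.} Let $P_2\ne P$ be a proper standard parabolic, with unipotent radical $N_2$. Its Levi factor has $m\ge2$ in \eqref{levi}. By Lemma \ref{strata}(1), we need only show that no conjugate of $\h_{N_2}$ lies in $\h_N+\h_{T_1}$. We may check this over the residue field of one place of $\Sigma$.

There $\h_N+\h_{T_1}$ consists of the matrices which vanish outside the first row and last column. On the other hand, $\h_{N_2}$ contains the whole upper right $2\times2$ block. A conjugate of it therefore contains all products $xy$, with $x$ in some plane of column vectors and $y$ in some plane of row vectors. We can choose $x$ with $x_i\ne0$ for some $i\ne1$, and $y$ with $y_j\ne0$ for some $j\ne2n$. Then $xy\notin\h_N+\h_{T_1}$.

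The long exact sequences of the stratification and Lemma \ref{strata}(2) now reduce us to showing that $\tH^*_c(Y_1,\sigma)_\theta$ is not negligible.

\emph{Step 2: the cohomology of $X^M$.} For a finite-dimensional smooth $\Delta_M$-module $V$, put $\Phi^i(V)=\tH_c^i(X^M,V)_\theta$, with the action of $\T[U_v]$ of Lemma \ref{strata}. Say that a simple $V$ is \emph{visible} if $\Phi^{d'}(V)$ is not negligible. We claim that, for any $V$:
\begin{enumerate}
\item[(a)] $\Phi^i(V)$ is negligible for $i<d'$;
\item[(b)] if $V$ has no visible Jordan--H\"older factor, every $\Phi^i(V)$ is negligible;
\item[(c)] if $V$ has a visible Jordan--H\"older factor, $\Phi^{d'}(V)$ is not negligible.
\end{enumerate}

Suppose first that $V=\zeta\boxtimes V'$ is simple. By the K\"unneth formula, $\Phi^*(V)$ is a direct sum of terms $V_1^*\boxtimes V_2^*$. Here $V_1^*\subset\tH^*(X^{T_1},\zeta)$ and $V_2^*\subset\tH_c^*(X^{G_{n-1}},V')$ are generalised eigenspaces for the Hecke operators of the two factors. The eigensystem of $V_2^*$ is generic, since up to scaling its Satake parameters are among those of $\m_\theta$. By Proposition \ref{middle}(1) and Lemma \ref{strata}(1), $V_2^i$ has rank zero for $i\ne d'$.

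At finite level, $X^{T_1}$ is a compact abelian Lie group on which the Hecke operators act by translation, and $\zeta$ has order prime to $l$. So in each degree its cohomology with coefficients in $\zeta$ is a sum of copies of $H^0$ as a Hecke module. Thus $V_1^0=0$ implies $V_1^*=0$. This proves (a) and (b) for simple $V$, and hence for all $V$.

For (c), choose a composition series of $V$. Let $V_0$ be its largest term without visible factors, and let $V_{\mathrm{vis}}\subset V/V_0$ be the next factor. Work modulo negligible representations. By (b), $\Phi^{d'}(V)\cong\Phi^{d'}(V/V_0)$. By (a), $\Phi^{d'}(V_{\mathrm{vis}})$ injects into the latter.

\emph{Step 3: some $H^j(N(\cO_K),\sigma)$ has a visible factor.} The function $\theta_1$ is a nonzero element of $\tH^0(X^{T_1},\xi)$. Together with the hypothesis $m_{\theta'}(\sigma')>0$, this shows that $\xi\boxtimes\sigma'$ is visible. That settles the spherical case.

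In the ordinary case, $\xi\boxtimes\sigma'_a$ is visible for every $a\in\F_l^\times$ for the same reason. Put $N^+=(N\cap R)(\cO_K)$, a free $\Z_l$-module of some rank $t$. It is normal in $N(\cO_K)$ and acts trivially on $\sigma$. The quotient is $(N\cap L)(\cO_K)$, which $z$ centralises. We have a $z$-equivariant spectral sequence
\[
H^i\bigl((N\cap L)(\cO_K),\sigma\otimes H^b(N^+,\F)\bigr)\Longrightarrow H^{i+b}(N(\cO_K),\sigma).
\]
Conjugation by $z$ is multiplication by $\varpi$ on $N^+$. Corestriction from $lN^+$ to $N^+$ is zero in degrees below $t$ and bijective in degree $t$. So $z$ is nilpotent on $H^b(N^+,\F)$ for $b<t$, and acts on $H^t(N^+,\F)=\delta$ by some $a\in\F_l^\times$. (This is the computation of \cite{Eme,Hau}.) It follows that
\[
H^{i+t}(N(\cO_K),\sigma)^{\ord}\cong H^i((N\cap L)(\cO_K),\sigma)\otimes\delta,
\]
with $z$ acting by $a$. By Lemma \ref{transfer} for $G_{n-1}$, the module $\xi\boxtimes\sigma'_a$ is a Jordan--H\"older factor of $H^*(N(\cO_K),\sigma)$.

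\emph{Step 4: conclusion.} Let $j$ be minimal such that $H^j(N(\cO_K),\sigma)$ has a visible factor, and take the $\theta$-part of \eqref{leray}. By (c), $E_2^{d',j}$ is not negligible. The differentials into it come from columns $i<d'$, which are negligible by (a). The differentials out of it go to rows below $j$, which are negligible by (b). So $\tH_c^{d'+j}(Y_1,\sigma)_\theta$ is not negligible.
\end{proof}

\section{Serre weights}\label{weights}

\subsection{}
This section is purely local. Let $N_n\subset\GL_n$ be the unipotent radical of the standard parabolic with Levi factor $\GL_1\times\GL_{n-1}$. Then $N_n(\cO_K)\cong\cO_K^{n-1}$ is abelian, so its cohomology is computed by a finite Koszul complex.

\begin{defn}
For a Serre weight $\sigma$ of $\GL_n(k)$, we define a set $\Xi(\sigma)$ of $n$-tuples of characters of $\cO_K^\times$, by induction on $n$. For $n=0$ it consists of the empty tuple. For $n\geq1$, it consists of the tuples $(\xi_1,\dots,\xi_n)$ such that $H^*(N_n(\cO_K),\sigma)$ has a Jordan--H\"older factor $\xi_1\boxtimes\sigma'$ with $(\xi_2,\dots,\xi_n)\in\Xi(\sigma')$.

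If $\rhobar$ is a sum of $n$ characters of $G_K$, let $\Wcoh(\rhobar)$ be the set of Serre weights $\sigma$ such that
\[
\rhobar|_{I_K}\cong\bigoplus_{i=1}^n\omega_{\xi_i}\ebar^{\,i-n}\quad\text{for some }(\xi_1,\dots,\xi_n)\in\Xi(\sigma).
\]
\end{defn}

For a reducible representation $V$, let $\Xi(V)$ be the union of the sets $\Xi(\sigma)$ over its Jordan--H\"older factors. The long exact sequence shows that $(\xi_1,\dots,\xi_n)\in\Xi(V)$ whenever $H^*(N_n(\cO_K),V)$ has a factor $\xi_1\boxtimes\sigma'$ with $(\xi_2,\dots,\xi_n)\in\Xi(\sigma')$. By Hochschild--Serre and induction, $\Xi(\sigma)$ contains every character of the torus that occurs in $H^*(N_B(\cO_K),\sigma)$.

\begin{rem}
Let $n=2$, let $e$ be the ramification index of $K$, and let $\sigma$ have highest weight $(a_{\kappa,1},a_{\kappa,2})$ at each $\kappa:k\hookrightarrow\F$. Write $\cO_K=\bigoplus_{i<e}W(k)\varpi^i$. The summands with $i>0$ act trivially on $\sigma$. Over $\F[[W(k)]]=\F[[(Y_\kappa)_\kappa]]$, where the $Y_\kappa$ are eigenvectors for $k^\times$, the module $\sigma$ is the quotient by the elements $Y_\kappa^{a_{\kappa,1}-a_{\kappa,2}+1}$. So the Koszul complex factors over $\kappa$.

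One finds that the exponent of $\omega_\kappa$ in $\omega_{\xi_1}\ebar^{\,-1}$ can be $a_{\kappa,1}+1+b$ or $a_{\kappa,2}+b$, for any $0\le b\le e-1$. Thus $\Wcoh(\rhobar)$ is the set $W^{\operatorname{explicit}}(\rhobar)$ of \cite{BLGG}. We do not use this below.
\end{rem}

The next lemma shows that tensoring with the Steinberg representation removes all cancellation. Let $\n$ and $\n_n$ be the Lie algebras of $N_B$ and $N_n$ over $k$. A subscript $\tau$ denotes extension of scalars along the embedding $k\hookrightarrow\F$ induced by $\tau$.

\begin{lem}\label{steinberg}
Let $V$ be a representation of $\GL_n(k)$. Then $\Xi(\St_n\otimes V)$ contains every character of the diagonal torus that occurs in
\[
V\otimes\bigotimes_{\tau:K\hookrightarrow\Qlbar}\textstyle\bigwedge^*\n_\tau^\vee .
\]
\end{lem}

\begin{proof}
We use induction on $n$. The restriction of $\St_n$ to the parabolic subgroup $(\GL_1\times\GL_{n-1})(k)\ltimes N_n(k)$ is induced from the representation $\St_{n-1}$ of its Levi factor. The projection formula and Shapiro's lemma therefore give
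\[
H^*(N_n(\cO_K),\St_n\otimes V)\cong\St_{n-1}\otimes V\otimes H^*(N_n(\varpi\cO_K),\F)
\]
as representations of $\cO_K^\times\times\GL_{n-1}(\cO_K)$. The last factor is the exterior algebra on $\Hom(N_n(\varpi\cO_K),\F)$. Filtering by powers of $\varpi$, we see that this space has graded module $\bigoplus_\tau\n_{n,\tau}^\vee$.

Decompose $V\otimes\bigotimes_\tau\bigwedge^*\n_{n,\tau}^\vee$ under $\GL_1(k)$ as $\bigoplus_{\xi_1}\xi_1\boxtimes V_{\xi_1}$. The cohomology above has the same Jordan--H\"older factors as $\bigoplus_{\xi_1}\xi_1\boxtimes(\St_{n-1}\otimes V_{\xi_1})$. The inductive hypothesis, applied to each $V_{\xi_1}$, gives the result.
\end{proof}

For $h\in\Z^n_+$, let $V(h)$ be the irreducible representation of $\GL_n$ in characteristic zero with highest weight $h$. Recall that its weights are exactly the $a\in\Z^n$ with $a\preceq h$.

\begin{cor}\label{lower}
If $\rhobar$ and $\lambda$ satisfy condition (2) of Theorem \ref{A}, then $\St_n\otimes\Wbar_\lambda$ has a Jordan--H\"older factor in $\Wcoh(\rhobar)$.
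\end{cor}

\begin{proof}
Each $a_\tau$ is a weight of $V(\lambda_\tau+\eta)$, and so of $V(\lambda_\tau)\otimes V(\eta)$. The character of $V(\eta)$ is $e^\eta\prod_{\alpha>0}(1+e^{-\alpha})$. Hence $a_\tau-\eta$ is the sum of a weight of $V(\lambda_\tau)$ and a weight of $\bigwedge^*\n^\vee$. Put $\xi_i=\prod_\tau\bar\tau^{a_{\tau,i}-(n-i)}$. By Lemma \ref{steinberg}, $(\xi_1,\dots,\xi_n)\in\Xi(\St_n\otimes\Wbar_\lambda)$. Finally $\omega_{\xi_i}\ebar^{\,i-n}=\prod_\tau\omega_\tau^{a_{\tau,i}}=\chi_i|_{I_K}$.
\end{proof}

The matching upper bound is well known (compare \cite{CaS} and the introduction to \cite{BGK}). We include the argument because we need it for all $K$ and all weights.

\begin{prop}\label{mazur}
In Theorem \ref{A}, (1) implies (2).
\end{prop}

\begin{proof}
Let $\rho:G_K\to\GL_n(\cO)$ be a semistable lift, and put $h_\tau=\lambda_\tau+\eta$. After a twist we may assume that these weights are nonnegative. Consider the Breuil--Kisin module of $\rho$ \cite{Kis}. It is a sum of free $\cO[[u]]$-modules of rank $n$, indexed by the embeddings $\kappa:k\hookrightarrow\F$. Write $\tau|\kappa$ if $\tau$ induces $\kappa$.

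The Frobenius matrix $\Phi_\kappa$ becomes invertible once $\prod_{\tau|\kappa}(u-\tau(\varpi))$ is inverted. Its elementary divisors at $u=\tau(\varpi)$ have exponents $h_\tau$. So each $r\times r$ minor of $\Phi_\kappa$ is divisible in $\cO[[u]]$ by
\[
\prod_{\tau|\kappa}(u-\tau(\varpi))^{h_{\tau,n}+\dots+h_{\tau,n-r+1}},
\]
and for $r=n$ the quotient is a unit.

The flag of subrepresentations $\chi_1\oplus\dots\oplus\chi_i$ gives a Frobenius-stable flag of direct summands in the reduction of the Breuil--Kisin module. In adapted bases the reduced matrices are triangular. Let $b_{\kappa,i}$ be the $u$-adic valuation of the $i$th diagonal entry. The principal minors show that $b_\kappa\preceq\sum_{\tau|\kappa}h_\tau$.

The $i$th graded piece is, up to an unramified twist, the reduction of the module of any crystalline character whose weights above $\kappa$ sum to $b_{\kappa,i}$. By \eqref{character}, $\chi_i|_{I_K}=\prod_\kappa\omega_\kappa^{b_{\kappa,i}}$. Finally, $b_\kappa$ is a weight of $\bigotimes_{\tau|\kappa}V(h_\tau)$. So it is a sum $\sum_{\tau|\kappa}a_\tau$ with $a_\tau\preceq h_\tau$.
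\end{proof}

\section{The main theorems}\label{main}

\subsection{}
We begin with the global theorem, which uses the spherical case.

\begin{proof}[Proof of Theorem \ref{C}]
Define $\theta$ by $\theta_i\circ\Art_F^{-1}=\psi_i\ebar^{\,2n-i}$. Choose $D$ prime to $lp$ and divisible by the conductors away from $l$. Then $\theta$ is generic, $\rbar_\theta=\rbar$, and $\theta_{i,\tv}^{-1}|_{\cO_K^\times}=\xi_i$.

We show by induction on $n$ that $m_\theta(\sigma)>0$. This holds for $n=0$. For $n\ge1$, apply Hochschild--Serre to $N(\cO_K)\subset N_B(\cO_K)$. It shows that $H^*(N(\cO_K),\sigma)$ has a factor $(\xi_1,\xi_{2n})\boxtimes\sigma'$ such that $(\xi_2,\dots,\xi_{2n-1})$ occurs in $H^*(N_B'(\cO_K),\sigma')$. By induction $m_{\theta'}(\sigma')>0$, and Theorem \ref{step} applies.

Now $H^d(X_{U^lJH},\sigma)_{\m_\theta}$ is the space of invariants of the pro-$l$ group $H$ in $\tH^d(\sigma)_\theta$, so it is nonzero. The last assertion is Theorem \ref{lift} with $\cS$ trivial.
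\end{proof}

The local theorem uses the ordinary case. Its crystalline half is Theorem \ref{B}.

\begin{thm}\label{local}
Let $\rhobar=\chi_1\oplus\dots\oplus\chi_n$ be a sum of characters of $G_K$, and let $\sigma\in\Wcoh(\rhobar)$. If $\sigma$ is a Jordan--H\"older factor of $\Wbar_\lambda$ (respectively of $\St_n\otimes\Wbar_\lambda$), then $\rhobar$ has a crystalline (respectively semistable) lift of Hodge type $\lambda$.
\end{thm}

\begin{proof}
Order the characters so that $\chi_i|_{I_K}=\omega_{\xi_i}\ebar^{\,i-n}$ with $(\xi_1,\dots,\xi_n)\in\Xi(\sigma)$.

\emph{Step 1: globalisation.} By weak approximation and Krasner's lemma, there are totally real fields of arbitrarily large degree with $K$ as a completion. Choose such an $F^+$ satisfying \eqref{degree}. Put $F=F^+F_0$, where $F_0$ is imaginary quadratic and $l$ splits in $F_0$. Let $p\ne l$ be a prime that splits completely in $F$.

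Let $\F_0$ be a finite field containing the elements $\chi_i(\Art_K\varpi)$. Choose $\beta_{n+1},\dots,\beta_{2n}\in\Flbar^\times$ whose orders are distinct primes not dividing $\#\F_0^\times$. Finitely many local components of a Hecke character of finite order can be prescribed \cite[Lemma 4.1.1]{CHT}. Prescribing them at $\tv$, at $\tv^c$ and above $p$, we can choose $\theta$ such that:
\begin{itemize}
\item $\theta_{i,\tv}\circ\Art_K^{-1}=\chi_i\ebar^{\,2n-i}$ for $i\le n$;
\item $\theta_{i,\tv}|_{\cO_K^\times}=\Nm^{-n}$ and $\theta_{i,\tv}(\varpi)=\beta_i$ for $i>n$;
\item the characters $\theta_{i,w}$, for $i\le n$ and $w|p$ a place of $F$, are unramified, and their orders are distinct primes not dividing $l-1$.
\end{itemize}
Take $D$ prime to $lp$ and divisible by the conductors away from $l$. The third condition makes $\theta$ generic. The restriction of $\theta_{i,\tv}^{-1}$ to $\cO_K^\times$ is $\xi_i\Nm^{-n}$ for $i\le n$, and $\Nm^n$ for $i>n$. We have $\theta(z)\in\F_0^\times$. By \eqref{eisenstein},
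\begin{equation}\label{big}
\rbar_\theta|_{G_K}=\rhobar\oplus\psi_{n+1}\oplus\dots\oplus\psi_{2n},\qquad\psi_i(\Art_K\varpi)\in\beta_i\F_l^\times .
\end{equation}

\emph{Step 2: a cusp form.} By the definition of $\Xi(\sigma)$, there are Serre weights $\sigma^{(m)}$ of $\GL_m(k)$, with $\sigma^{(n)}=\sigma$, such that $\xi_{n-m+1}\boxtimes\sigma^{(m-1)}$ occurs in $H^*(N_m(\cO_K),\sigma^{(m)})$. Put $\theta^{(m)}=(\theta_{n-m+1},\dots,\theta_n)$, and consider the representation
\[
\cW_m=(\sigma^{(m)}\otimes\Nm^{m-n}\circ\det)\boxtimes(\Nm^{n-m}\circ\det)
\]
of $\GL_m(k)\times\GL_m(k)$.

For the group $G_m$ in the ordinary case, $N\cap L$ is the product of $N_m$ in the first block and the last column group in the second block. Take the given factor in the cohomology of the former, and $H^0$ of the latter. By \eqref{delta}, the module $H^*((N\cap L)(\cO_K),\cW_m)\otimes\delta$ has the factor
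\[
(\xi_{n-m+1}\Nm^{-n},\Nm^n)\boxtimes\cW_{m-1}.
\]
Theorem \ref{step} and induction now give $m_{\theta^{(m)}}(\cW_m)>0$ for all $m\le n$. In particular $m_\theta(\sigma\boxtimes1)>0$.

Choose a multiple $C$ of $q-1$ which exceeds every $\lambda_{\tau,1}$. Put $\mu_\tau=(C,\dots,C,\lambda_\tau)\in\Z_+^{2n}$. Let $\cS$ be trivial in the crystalline case, and let $\cS=\cO[\GL_n(k)/B(k)]\boxtimes1$ in the semistable case, where $B$ is the Borel subgroup. In the second case the reduction of $\cS$ contains $\St_n\boxtimes1$.

On $\Wbar_\mu$, the element $z$ is the projection onto the weight spaces whose first $n$ coordinates have the least possible sum. So $\Wbar_\mu^{\ord}$ is the reduction of a lattice in $W_\lambda[1/l]\boxtimes\prod_\tau(\tau\circ\det)^C$. It has the same Jordan--H\"older factors as $\Wbar_\lambda\boxtimes1$. By hypothesis and Lemma \ref{transfer}, $\sigma\boxtimes1$ is a factor of $\Wbar_\mu\otimes\cS$.

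Theorem \ref{lift} now gives a cuspidal $\pi$ of weight $\mu$ at $v$, with residual representation $\rbar_\theta$. It also gives an eigenvalue $\alpha_\mu\beta$ of $[JzJ]$ on $(\pi_v\otimes\cS)^J$, where $\beta$ is a unit with reduction in $\F_0^\times$.

\emph{Step 3: a subrepresentation.} By Jacquet's lemma, the part of $(\pi_v\otimes\cS)^J$ on which $[JzJ]$ is invertible maps isomorphically onto $((\pi_v)_{R(K)}\otimes\cS)^{L(\cO_K)}$. Under this map $[JzJ]$ becomes $q^{n^2}z$. So the normalised Jacquet module of $\pi_v$ has an irreducible subquotient $\pi_1\boxtimes\pi_2$ such that:
\begin{itemize}
\item $\pi_2$ is spherical;
\item $\pi_1$ is spherical in the crystalline case, and has an Iwahori-fixed vector in the semistable case;
\item the central character of $\pi_1$ takes the value $q^{-n^2/2}\alpha_\mu\beta$ at $\varpi$.
\end{itemize}
In particular the cuspidal support of $\pi_v$ consists of unramified characters. By Theorem \ref{galois}, $r=r(\pi)|_{G_K}$ is semistable of Hodge type $\mu$. The $n$ eigenvalues of $\varphi^f$ that come from $\pi_1$ have product
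\[
\alpha=q^{n(2n-1)/2}\cdot q^{-n^2/2}\alpha_\mu\beta=q^{n(n-1)/2}\alpha_\mu\beta .
\]

Normalise valuations so that $q$ has valuation $1$. Let $s_1\le\dots\le s_{2n}$ be the Hodge slopes of $r$, so that $s_i$ is the average over $\tau$ of the $i$th smallest weight. The $n$ smallest weights at $\tau$ are $\lambda_\tau+\eta$. Hence $\alpha$ has valuation $s_1+\dots+s_n$. The choice of $C$ gives $s_{n+1}\ge s_n+2$.

The Newton polygon lies on or above the Hodge polygon, so the two meet at $n$. It follows that the eigenvalues coming from $\pi_1$ have valuation at most $s_n$, and that those coming from $\pi_2$ have valuation at least $s_{n+1}$. The cuspidal supports of $\pi_1$ and $\pi_2$ are therefore disjoint and unlinked. By \cite{Zel}, $\pi_v$ is induced from two irreducible representations with these supports, and by the geometric lemma they are $\pi_1$ and $\pi_2$. Thus $\rec(\pi_v)=\rec(\pi_1)\oplus\rec(\pi_2)$.

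Let $D_1\subset D_{\mathrm{st}}(r)$ be the $(\varphi,N)$-submodule corresponding to $\pi_1$. It has rank $n$, and its monodromy vanishes if $\pi_1$ is spherical. With the induced filtration, and with the above normalisation, we have
\[
s_1+\dots+s_n\le t_H(D_1)\le t_N(D_1)=s_1+\dots+s_n .
\]
The first inequality holds for any submodule of rank $n$, and the second is weak admissibility. So $D_1$ is weakly admissible, and it carries the $n$ smallest weights at every $\tau$. It corresponds to a subrepresentation $\rho\subset r$ of Hodge type $\lambda$, which is crystalline (respectively semistable).

\emph{Step 4: its reduction.} By \eqref{character},
\[
\det\rho(\Art_K\varpi)=\beta\cdot\bigl(q/N_{K/\Ql}\varpi\bigr)^{n(n-1)/2},
\]
which reduces to an element of $\F_0^\times$. The semisimplified reduction of $\rho$ is the sum of $n$ of the $2n$ characters in \eqref{big}. No nonempty product of distinct $\beta_i$ lies in $\F_0^\times$, so no $\psi_i$ can occur. The semisimplified reduction is therefore $\rhobar$.

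Finally, choose an integral model of $\rho$ with upper triangular reduction. Conjugate it by $\diag(x^{n-1},\dots,x,1)$, where $x\in\Zlbar$ has small positive valuation. The result is integral and has diagonal reduction, so it is a lift of $\rhobar$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Proposition \ref{mazur} shows that (1) implies (2). Corollary \ref{lower} and Theorem \ref{local} show that (2) implies (1).

Suppose that $K$ is unramified, and put $\lambda'_\tau=l\lambda_{\tau^+}+(l-1)\eta$. By Weyl's character formula, the character of $V(\lambda'_\tau)$ is that of $V((l-1)\eta)$ times the Frobenius twist of that of $V(\lambda_{\tau^+})$. The representation of weight $(l-1)\eta$ at every $\tau$ reduces to $\St_n$. So $\Wbar_{\lambda'}$ and $\St_n\otimes\Wbar_\lambda$ have the same Jordan--H\"older factors. By Corollary \ref{lower} and Theorem \ref{local}, $\rhobar$ has a crystalline lift with weights $\lambda'_\tau+\eta=l(\lambda_{\tau^+}+\eta)$.
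\end{proof}

A Hodge type for $K$ gives one for each finite extension, by restriction of embeddings.

\begin{cor}\label{inertial}
Let $\rhobar:G_K\to\GL_n(\Flbar)$ be semisimple, and let $\lambda$ be a Hodge type. The following are equivalent.
\begin{enumerate}
\item Over some finite unramified extension of $K$, the representation $\rhobar$ has a semistable lift of Hodge type $\lambda$.
\item Over some finite unramified extension of $K$, the representation $\rhobar$ is a sum of characters satisfying condition (2) of Theorem \ref{A}.
\end{enumerate}
\end{cor}

\begin{proof}
Each irreducible summand of $\rhobar$ is induced from a character of an unramified extension. So $\rhobar$ is a sum of characters over every sufficiently large unramified extension. Semistable lifts restrict to semistable lifts, and the result follows from Theorem \ref{A}.
\end{proof}

\appendix
\section{The cohomological degrees of the boundary}\label{appendix}

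\subsection{}
This is the only place where the size of $g$ matters. We use two results from the literature.
\begin{itemize}
\item Let $r$ be the dimension of the closure of $\cO_{F^+}^\times$ in $(\cO_{F^+}\otimes\Z_l)^\times$. Then $r\ge(g-1)/2$, by Waldschmidt \cite{Wal}. So \eqref{degree} gives $r>4n^2[K:\Ql]$.
\item At infinite level above $l$, the compactly supported mod $l$ cohomology of a Shimura variety of Hodge type vanishes above its complex dimension \cite[Corollary 4.2.2]{Sch}. As in \cite[\S5]{Sch}, this applies to the spaces for the groups $G_j$.
\end{itemize}
We also use a consequence of the Cartan--Leray spectral sequence. Let $Y'\to Y$ be a finite Galois covering with group $\Gamma$, and let $\mathcal L$ be a local system on $Y$. Then $R\Gamma_c(Y,\mathcal L)$ is the complex of derived $\Gamma$-coinvariants of $R\Gamma_c(Y',\mathcal L)$. So vanishing of $H_c^i$ above a given degree descends from $Y'$ to $Y$. The same holds for direct limits over compatible towers.

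\begin{prop}\label{bound}
For every finite-dimensional smooth representation $\cW$ of $J$, we have $\tH^i_\partial(\cW)=0$ for $i\ge d-1$.
\end{prop}

\begin{proof}
We first pass to infinite level at all places above $l$, and show that
\begin{equation}\label{full}
\varinjlim_{U_l}H^i(\partial X_{U^lU_l},\F)=0\qquad\text{for }i>d-1-r .
\end{equation}
It suffices to prove this for the compactly supported cohomology of each stratum. Let its Levi factor $M$ be as in \eqref{levi}, so that $m\geq1$. Write $C(\cdot)$ for locally constant $\F$-valued functions.

The nilmanifold fibres have no higher cohomology in the limit. So it suffices to treat $H_c^i(\Gamma\backslash\mathcal X,C(U_M))$. Here $\mathcal X$ is the symmetric space of $M$, the group $U_M\subset M(F^+\otimes\Ql)$ is open and pro-$l$, and $\Gamma\subset M(F^+)\cap U_M$ is a neat congruence subgroup.

After passing to a normal subgroup of finite index, we may assume that $\Gamma=Z\times\Gamma_1\times\Gamma_2$, where:
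\begin{itemize}
\item $Z\cong\Z^{g-1}$ has finite index in $\cO_{F^+}^\times$, and is central in the factor $\GL_{m_1}(F)$;
\item $\Gamma_1$ lies in $\SL_{m_1}(F)\times\prod_{i>1}\GL_{m_i}(F)$;
\item $\Gamma_2$ is a congruence subgroup of $G_{n-m}(F^+)$.
\end{itemize}
Correspondingly
\[
\Gamma\backslash\mathcal X=(Z\backslash\R^{g-1})\times(\Gamma_1\backslash\mathcal X_1)\times(\Gamma_2\backslash\mathcal X_2).
\]
The first two factors have total dimension $\sum_i(m_i^2g-1)\le m^2g-1$.

Choose $r$ elements of a basis of $Z$ whose $l$-adic logarithms are linearly independent over $\Ql$. They span a direct summand $Z_1\subset Z$ with closure $\overline Z_1\cong\Z_l^r$. Put $U_2=U_M\cap G_{n-m}(F^+\otimes\Ql)$. As a representation of $\overline Z_1\times U_2$, the space $C(U_M)$ is a sum of copies of $C(\overline Z_1)\otimes C(U_2)$.

We have $H^j(Z_1,C(\overline Z_1))=0$ for $j>0$. By Scholze's theorem, $H^j_c(\Gamma_2\backslash\mathcal X_2,C(U_2))=0$ for $j>(n-m)^2g$. Now view $\Gamma\backslash\mathcal X$ as a bundle with fibre $(Z_1\backslash\R^r)\times(\Gamma_2\backslash\mathcal X_2)$. Its base has dimension at most $m^2g-1-r$. The Leray spectral sequence gives vanishing above degree
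\[
(m^2g-1-r)+(n-m)^2g\le d-1-r,
\]
which proves \eqref{full}.

Let $J_0\subset J$ be an open normal uniform subgroup which acts trivially on $\cW$. Its cohomological dimension is $4n^2[K:\Ql]\le r-1$. By \eqref{full} and Hochschild--Serre, the proposition holds with $J_0$ in place of $J$. Descending along the coverings with group $J/J_0$ completes the proof.
\end{proof}

\end{document}
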